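\documentclass[12pt]{article}

\usepackage{latexsym,amssymb,amsmath}

\newcommand{\Z}{\mathbb Z}
\newcommand{\bs}{\backslash}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}

\newtheorem{lem}{Lemma}[section]
\newtheorem{co}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}

\newenvironment{proof}{\noindent\textbf{Proof.}}{\hspace*{\fill}$\Box$\par\medskip}

\begin{document}
\title{Irreducible free by cyclic groups and subgroup tameness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that in a word hyperbolic free by cyclic group with fully
irreducible monodromy, the convex core of any finitely generated subgroup
consists of a compact part and finitely many periodic ends. Thus the
subgroup is either quasiconvex or contains the base of an ascending HNN
decomposition of a finite index subgroup. This is the analogue of the
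tameness and covering theorems for Kleinian groups. It proves a corrected
form of the subgroup tameness conjecture for these groups, and we show that
the correction is necessary. As consequences, finitely generated subgroups
are at most exponentially distorted and the membership problem is decidable.
\end{abstract}

\section{Introduction}
If a word hyperbolic group acts properly and cocompactly on a CAT(0) cube
complex then a good deal is known about its subgroups. The group is
virtually special \cite{agol,hagw}, so it has a finite index subgroup in
which every non abelian subgroup surjects $F_2$ (the strongest Tits
alternative of \cite{am}) and all of its quasiconvex subgroups are
separable. By \cite{hw1} this applies to every word hyperbolic free by
cyclic group $F\rtimes_\alpha\Z$, where $F$ is free of finite rank. Button
showed in \cite{but} that the first conclusion, along with several other
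consequences of virtual specialness, also holds for tubular free by cyclic
groups. He points out that subgroup separability is not among the good
properties of these groups, and by \cite{lnw} it can fail in the hyperbolic
case too. Here we reach the limit of what the cube complex provides. The
strongest Tits alternative only describes a subgroup as an abstract group,
and the separability theorem only covers quasiconvex subgroups. Neither
tells us what the other finitely generated subgroups are, how distorted they
can be, or whether we can recognise their elements.

For a closed hyperbolic 3-manifold there is a complete answer. The tameness
theorem of Agol \cite{agt} and Calegari - Gabai \cite{cg}, together with the
covering theorem of Thurston and Canary \cite{can}, says that a finitely
generated subgroup is either quasiconvex or a virtual fibre. For free by
cyclic groups we must also allow for ascending HNN extensions. Let us call a
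finitely generated subgroup $S$ of $G$ a {\em semi-fibre} if there is
$g\in G$ such that $gSg^{-1}\leq S$, the group $\langle S,g\rangle$ has
finite index in $G$, and $\langle S,g\rangle$ has a homomorphism to $\Z$
sending $S$ to 0 and $g$ to 1. The subgroup tameness conjecture arose at an
AIM workshop in 2023 and appears as \cite{aw} Problem 1.5 and \cite{lin}
Conjecture 1.3. It states that if the mapping torus $G$ of a fully
irreducible injective endomorphism of $F$ is word hyperbolic then every
finitely generated subgroup of $G$ is quasiconvex or a semi-fibre.

For automorphisms, Mitra \cite{mss} proved this for subgroups lying in the
fibre $F$. As for a general finitely generated subgroup $H$ of infinite
index, it is finitely presented by Feighn - Handel \cite{fh}, it contains no
mapping torus of a non trivial finite rank free group by Mutanguha
\cite{mut}, and Linton \cite{lin} deduced that it is itself a locally
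quasiconvex hyperbolic group. These results concern the intrinsic structure
of $H$. They leave open how $H$ sits in $G$, and the membership problem for
mapping tori of free groups is also raised in \cite{lin}.

In this paper we determine how $H$ sits in $G$ for all of the groups in the
conjecture. Our main result, Theorem \ref{main}, says that the convex core
of $H\bs G$ consists of a compact part and finitely many ends, each of which
is one half of an infinite cyclic cover of a finite cover of the
presentation complex. Hence, in Corollary \ref{alt}, a finitely generated
subgroup of infinite index is quasiconvex if and only if it does not
{\em contain} a semi-fibre. The conjecture as originally worded is false,
because we will see in Example 6.1 that a semi-fibre can be a proper free
factor of a subgroup which is neither quasiconvex nor a semi-fibre.

The difficulty is that $N=H\cap F$ is usually infinitely generated. In
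Section 2 we approximate $N$ by finitely generated subgroups whose core
graphs are, near their branch vertices, invariant under the monodromy apart
from a bounded error. The bound comes from an Euler characteristic count in
the manner of \cite{fh}, and the way we record local geometry is adapted
from the subset currents of \cite{kn}. In Section 3 we exploit this with two
quantities which essentially cannot decrease under the monodromy and
therefore can hardly increase. The outcome is Theorem \ref{narrow}: the
convex core is exhausted by finite sets with boundaries of bounded size.
These boundaries take the place of the surfaces of bounded area that exit a
degenerate end of a 3-manifold. Irreducibility enters through the
connectedness of Whitehead graphs, as it does in \cite{bfh} for finitely
generated subgroups of $F$. Section 4 then follows the plan of the covering
theorem, by finding two boundaries of the same shape and gluing them
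together.

In Section 5 we deduce that finitely generated subgroups are at most
exponentially distorted (Proposition \ref{dist}) and that a single algorithm
decides membership in all of them (Theorem \ref{memb}). We also show that
the separable ones are exactly the quasiconvex subgroups and the virtual
fibres, and that they all admit Cannon - Thurston maps. Section 6 contains
examples, including known ones which show that irreducibility cannot be
dropped.

\section{Almost invariant subgroups of the fibre}
Throughout, $F$ is a non abelian free group of finite rank. In this section
$G=F\rtimes_\alpha\langle t\rangle$, where $twt^{-1}=\alpha(w)$, and $H$ is
a finitely generated subgroup containing $t$. We put $N=H\cap F$ and assume
that $N$ is not cyclic. Thus $\alpha(N)=N$, there is a finite set $W$ such
that $N$ is generated by the sets $\alpha^i(W)$ for $i\in\Z$, and we can
identify $H\bs G$ with $N\bs F$. The conjugation action of $G$ on $F$ gives
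an action on $\partial F$. We write $\partial U\subseteq\partial F$ for the
limit set of a subgroup $U$ of $F$. The set $\partial N$ is preserved by $H$
and has no isolated points.

By an $F$-{\em tree} we mean a simplicial tree $T$, with edges of length 1
and no vertices of valence 1, on which $F$ acts freely and cocompactly. Let
$\cK$ be the compact space of non empty closed subsets of $\partial F$ with
the Hausdorff topology. For $K\in\cK$ let $T(K)$ be the union of the lines
in $T$ with both ends in $K$. A {\em branch vertex} of $K$ is a vertex of
valence at least 3 in $T(K)$. The branch vertices cut $T(K)$ into
{\em arcs}, which may be infinite.

A {\em pattern} is a compact open subset $P$ of $\cK$ whose members all have
at least three points. This notion does not involve a tree, and $G$ permutes
the patterns. However in any $F$-tree $T$ it has a concrete meaning: $P$ is
a pattern exactly when there is a ball $B\subseteq T$ such that membership
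of $K$ in $P$ depends only on $T(K)\cap B$ and forces this finite tree to
have a vertex of valence at least 3. Indeed the condition that $T(K)$
contains a given edge is both open and closed, and these conditions and
their negations generate the topology at any $K$ with at least two points.

If $U\leq N$ is finitely generated and $P$ is a pattern, we define a
function on $N\bs F$ by
\[c^P_U(Ng)=\#\{Uh\in U\bs F:\ Nh=Ng\mbox{ and }h^{-1}\partial U\in P\}.\]
This counts the places in the core graph $U\bs T(\partial U)$ at which $P$
is seen, sorted according to their images in $N\bs T$. It has finite
support, it vanishes if $U$ is cyclic, and it is unchanged on conjugating
$U$ in $N$. For a finite family $\cU$ of such subgroups we let $c^P_\cU$ be
the sum of the functions $c^P_U$, and $\|\cdot\|$ will be the $\ell^1$ norm.
In particular a finite graph $Z$ with an immersion to $N\bs T$ determines a
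family, with one member for each component, and hence a function $c^P_Z$. We
write $\rho(Z)$ for the sum of $-\chi$ over the components of $Z$ which are
not trees.

\begin{lem} \label{del}
Given a pattern $P$ and an $F$-tree $T$, there is a constant $C$ such that
if $Z$ is a finite graph immersed in $N\bs T$ and $Z'$ is a subgraph of $Z$
then
\[\|c^P_Z-c^P_{Z'}\|\leq C(\rho(Z)-\rho(Z')).\]
\end{lem}
\begin{proof}
On splitting $P$ into finitely many patterns, we can assume that it
prescribes $T(K)\cap B$ completely. Choose a branch vertex of this finite
tree. The cosets counted by $c^P_Z$ then correspond to those branch vertices
of the core of $Z$ whose neighbourhoods of some fixed radius $R$ have a
prescribed form over $F\bs T$. The image of the branch vertex in $N\bs T$
determines the coset $Nh$.

Isolated vertices play no part, so it is enough to delete a single edge. If
this edge is not in the core of a component of rank at least 2 then neither
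$\rho$ nor $c^P$ changes. Otherwise $\rho$ drops by 1. The core loses the
arc containing the edge, together with one further arc if the first was a
loop at a vertex of valence 3. These arcs have at most two endpoints between
them, and the neighbourhood of a branch vertex is affected only if it is
within $R$ of one of these endpoints.
\end{proof}

\begin{prop} \label{approx}
There is a sequence $\cU_1,\cU_2,\ldots$ of finite families of finitely
generated subgroups of $N$ such that\\
(i) there are $U_n\in\cU_n$ with each element of $N$ lying in $U_n$ for all
large $n$;\\
(ii) for every pattern $P$ and every $j\in\Z$, the norm
$\|c^P_{\alpha^j\cU_n}-c^P_{\cU_n}\|$ is bounded independently of $n$.
\end{prop}
\begin{proof}
Join a basis of $F$ to its image under $\alpha^{-1}$ by elementary Nielsen
moves, and let $T_0,\ldots ,T_m$ be the corresponding Cayley trees. For
$1\leq i\leq m$ there is an $F$-tree $S_i$ from which each of $T_{i-1}$ and
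$T_i$ is obtained by collapsing one orbit of edges. (For the move replacing
$a$ by $ab$, take three edges $x,y,z$ from one vertex to another, with
$a=zx^{-1}$, $b=xy^{-1}$ and a loop for each other generator, and collapse
either $x$ or $y$.) We attach $(N\bs S_i)\times[0,1]$ to $N\bs T_{i-1}$ and
$N\bs T_i$ by these maps, and identify $N\bs T_m$ with $N\bs T_0$ by the
isomorphism that $\alpha$ induces. This gives a 2-complex $X$, made of
squares and triangles, with fundamental group $H$. Suppose that $H$ is
generated by $r$ edge loops at the base vertex.

Enumerate $N$ and represent its first $n$ elements by reduced loops in
$N\bs T_0$. In the 1-skeleton of $X$ each of these is homotopic to a product
of the $r$ generating loops, their inverses and conjugates of boundaries of
2-cells. Form the wedge of the $r$ loops and, for each conjugate that is
needed, a path with a 2-cell at its end. Now fold edges until the 1-skeleton
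is immersed in that of $X$, and identify 2-cells with the same boundary and
the same image. We obtain a finite connected complex $Y$ immersed in $X$, to
which our $n$ reduced loops lift as loops. Since $\pi_1Y$ is generated by
$r$ elements, we have $-\chi(Y)\leq r$.

Let $Z_i$ be the part of $Y$ over $N\bs T_i$. Let $Q_i$ be the part over
$(N\bs S_i)\times\{1/2\}$, which is a graph immersed in $N\bs S_i$. The
pullback of $Z_i$ under the collapse $N\bs S_i\rightarrow N\bs T_i$ is
obtained by expanding each vertex to an edge, so it has the same $\rho$ as
$Z_i$ and determines the same subgroups. The natural map from $Q_i$ to this
pullback is injective on vertices, because the 1-skeleton of $Y$ is
immersed, and so it is an embedding. The same holds with $Z_{i-1}$ in place
of $Z_i$.

Thus $Y$ is a connected graph of spaces. Its vertex spaces are the
components of $Z_1,\ldots ,Z_m$ and its edge spaces, which are
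$\pi_1$-injective, are the components of $Q_1,\ldots ,Q_m$. We can assume
that the vertex space at the base point is not a tree. A maximal tree in the
underlying graph assigns to every other vertex space a different adjacent
edge space, and if the former is a tree then so is the latter. Hence there
are at least as many trees among the edge spaces as among the vertex spaces,
which gives
\[\sum_{i=1}^m(\rho(Z_{i-1})-\rho(Q_i))=\sum_{i=1}^m(\rho(Z_i)-\rho(Q_i))
\leq-\chi(Y)\leq r.\]
By Lemma \ref{del} in the trees $S_i$ we have
$\|c^P_{Z_0}-c^P_{Z_m}\|\leq 2Cr$, where $C$ depends only on $P$.

Let $\cU_n$ be the family determined by $Z_0$, so that (i) holds. The family
determined by $Z_m$ is $\alpha^{-1}\cU_n$, so we have (ii) for $j=-1$. The
other values of $j$ follow from the triangle inequality and the identity
$c^P_{\alpha U}(N\alpha(g))=c^{t^{-1}P}_U(Ng)$.
\end{proof}

Note: by (i) we have $\partial U_n\rightarrow\partial N$ in $\cK$.
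Consequently if $\|c^P_{\cU_n}\|$ is bounded then there are only finitely
many cosets $Hg$ with $g^{-1}\partial N\in P$.

\section{Narrow convex cores}
An injective endomorphism of $F$ is {\em fully irreducible} if no positive
power sends a non trivial proper free factor into a conjugate of itself. An
automorphism is {\em atoroidal} if no positive power fixes a non trivial
conjugacy class, which by \cite{bri} is equivalent to $F\rtimes_\alpha\Z$
being word hyperbolic. We will call a torsion free group {\em virtually
irreducible} if it has a finite index subgroup $F\rtimes_\alpha\Z$ with
$\alpha$ fully irreducible and atoroidal.

If $H$ is a subgroup of a word hyperbolic group $G$, we regard $H\bs G$ as
the quotient of a Cayley graph. The {\em convex core} is the image in
$H\bs G$ of the union of all geodesics between elements of $H$, so it is
finite exactly when $H$ is quasiconvex. If $H$ is infinite then this union
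is at finite Hausdorff distance from the union of the geodesics with both
ends in the limit set $\Lambda H\subseteq\partial G$.

The {\em boundary} of a set of vertices in a graph consists of the edges
with exactly one endpoint in the set. We say that a set $A$ of vertices is
{\em narrow} if there is $C$ such that every finite subset of $A$ lies in a
finite set with at most $C$ boundary edges. In connected graphs of bounded
valence, narrowness is preserved by taking subsets, finite unions, bounded
neighbourhoods, preimages under quasi-isometries and images under covering
maps. Our aim is to show that convex cores are narrow.

Until Theorem \ref{narrow} we keep the notation of Section 2 and assume that
$\alpha$ is fully irreducible and atoroidal. We need the following results.

\begin{prop} \label{quote}
(i) (\cite{bh}, \cite{bfh}, see also \cite{kiw}) There is an $F$-tree $T$
and a train track map $f:T\rightarrow T$ for $\alpha$. That is,
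$f(wx)=\alpha(w)f(x)$, vertices are sent to vertices, and every iterate of
$f$ is injective on every edge. The transition matrix of $f$ has a positive
power, and at each vertex the Whitehead graph is connected. The vertices of
this graph are the incident edges, with two of them joined if they are
consecutive in the image of some edge under an iterate of $f$.\\
(ii) (\cite{bfh}, \cite{bri}) There are $k\geq 1$ and $\kappa>1$ such that
\[\max\{|\alpha^k(w)|,|\alpha^{-k}(w)|\}\geq\kappa|w|
\mbox{ for all }w\in F.\]
(iii) (\cite{mct}) The inclusion of $F$ in $G$ extends continuously to a
map $\iota:\partial F\rightarrow\partial G$, which is necessarily
$G$-equivariant.
\end{prop}

Fix such a tree $T$ for $\alpha$, and another one $T'$ for $\alpha^{-1}$.
Everything we do in $T$ has a counterpart in $T'$. By iteration, (ii) also
holds with $jk$ and $\kappa^j$ in place of $k$ and $\kappa$. Therefore on
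replacing $t$ by a suitable power, and $G,H$ by the corresponding finite
index subgroups, we can assume the following for both trees. The image of
every edge has length at least 2, and images of edges under $f$ itself
suffice to connect the Whitehead graphs. Moreover (ii) holds for $k=1$ and
for a value $\kappa\geq 2$ so large that
\begin{equation} \label{flare}
\max\{d(fx,fy),d(f^-x,f^-y)\}\geq 2d(x,y)
\end{equation}
whenever $x,y\in T$ are far enough apart. Here $f^-:T\rightarrow T$ is a
fixed Lipschitz map with $f^-(wx)=\alpha^{-1}(w)f^-(x)$. The maps $f$ and
$f^-$ are coarsely inverse quasi-isometries which act on $\partial F$ as $t$
and $t^{-1}$. In particular they preserve convex hulls and medians up to a
bounded error.

We now take the families $\cU_n$ from Proposition \ref{approx}. When we
count arcs or other features of a family, we mean the sum over its members
$U$ of the number of $U$-orbits of these in $T(\partial U)$. Such a number
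is called bounded if it is bounded independently of $n$.

Our first task is to count long arcs. Fix a large integer $L$. A {\em prong}
of $K\in\cK$ is an arc of length at least $L$ together with a choice of
endpoint $v$, its {\em foot}. A prong determines, and is determined by, the
ordered partition $(K_1,K_2)$ of $K$ into the points on the same side of the
arc as $v$ and the rest. For an integer $l\geq L$ we say that the prong
{\em doubles at} $l$ if the arc contains a point $v(l)$ at distance $l$ from
$v$ and $d(fv,fv(l))\geq 2l$. It is a {\em forward} prong if it doubles at
$L$, and a {\em backward} prong if the same holds for $f^-$. By
(\ref{flare}) every prong is of at least one of these kinds.

\begin{lem} \label{prong}
The following holds if $L$ is large enough. Suppose that a prong of $K$,
with foot $v$ and partition $(K_1,K_2)$, doubles at $l$. Then $tK$ has a
prong with partition $(tK_1,tK_2)$. Its foot is at uniformly bounded
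distance from $fv$, and it doubles at both $l$ and $l+1$.
\end{lem}
\begin{proof}
The constants in this proof depend only on $f$ and $f^-$. The segment
$[v,v(l)]$ is the bridge between $A_1=T(K_1)$ and the convex hull $A_2$ of
$K_2\cup\{v(l)\}$. Let $A_1'=T(tK_1)$ and let $A_2'$ be the convex hull of
$tK_2\cup\{fv(l)\}$. These are at bounded Hausdorff distance from $fA_1$ and
$fA_2$, so every geodesic from $A_1'$ to $A_2'$ passes close to both $fv$
and $fv(l)$. Hence $A_1'$ and $A_2'$ are disjoint, and the ends of the
bridge between them are within a constant $C$ of $fv$ and $fv(l)$. This
bridge has length at least $2l-2C\geq l+1$. Its end $v'$ in $A_1'$ is a
branch vertex of $tK$ and there are none in its interior, so it begins the
required prong.

For $l'=l$ or $l+1$, the points $v'$ and $v'(l')$ are close to
$[fv,fv(l)]$, so their images under $f^-$ are within a constant $C'$ of
$[v,v(l)]$. These images are then at most $l+2C'<2l'$ apart, and
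(\ref{flare}) shows that the prong doubles at $l'$.
\end{proof}

We fix $L$ so that this holds for both directions in both trees. Each
forward prong of $K$ now has a {\em successor}, which is a forward prong of
$tK$, and its $i$th successor has length at least $L+i$. Backward prongs
have successors in $t^{-1}K$ in the same way.

\begin{co} \label{arcs}
(i) For any $L'$ and $j$, the number of arcs of $\alpha^j\cU_n$ with length
between $L$ and $L'$ is bounded, and $\partial N$ has finitely many
$N$-orbits of such arcs.\\
(ii) There are finitely many forward prongs of $\partial N$ which, along
with their iterated successors, represent all $N$-orbits of forward prongs.
The same is true of backward prongs.
\end{co}
\begin{proof}
The sets $K$ having a forward prong that starts with a given segment of
length $L$ form a pattern, and there are finitely many $F$-orbits of such
segments. So by Proposition \ref{approx} the numbers of forward prongs of
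$\alpha^{j-1}\cU_n$ and of $\alpha^j\cU_n$ differ by a bounded amount. Call
a forward prong of $K$ {\em new} if it is not the successor of a forward
prong of $t^{-1}K$. As taking successors is injective and equivariant, the
number of new prongs of $\alpha^j\cU_n$ is bounded for each $j$.

Having a new prong that starts with a given segment is also a pattern. This
is because a predecessor would have to start with one of finitely many
segments, and for each of these the two partitions correspond exactly when
$K$ misses a certain open and closed subset of $\partial F$. So by the note
after Proposition \ref{approx}, $\partial N$ has finitely many $N$-orbits of
new prongs.

A forward prong of length at most $L'$ is the $i$th successor of a new prong
for some $0\leq i\leq L'-L$, and the arcs of $\partial N$ are all finite.
Together with the same argument for backward prongs, this proves both parts.
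\end{proof}

Next we look at the places where all arcs are short. A segment in $T$ is
{\em legal} if every iterate of $f$ is injective on it. Let $C$ be such that
$f$ preserves medians and geodesics up to an error of $C$, and fix an
integer $M\geq 2C$ (which also serves for $T'$). An edge of $T$ is
{\em crowded} for $K$ if it is the middle edge of a legal segment of length
$2M+1$ in $T(K)$, every edge of which lies in an arc of length less than
$L$. For a given edge this condition is a pattern, and it continues to hold
if $K$ is enlarged.

A {\em transition} is a pair $(e,e')$ of edges of $T$ with
$e'\subseteq f(e)$. Let $D$ be the graph whose vertices are the pairs
$(e,j)$, for $e$ an edge of $T$ and $j\in\Z$, with $(e,j)$ joined to
$(e',j+1)$ for every transition $(e,e')$. Then $G$ acts freely and
cocompactly on $D$ by $w(e,j)=(\alpha^j(w)e,j)$ and $t(e,j)=(e,j-1)$. The
graph $D$ is connected because the Whitehead graphs are, so $H\bs D$ is
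quasi-isometric to $H\bs G$. Its vertices are the edges of $N\bs T$ and its
edges are the $N$-orbits of transitions, where $a\in N$ sends $(e,e')$ to
$(ae,\alpha(a)e')$.

\begin{prop} \label{crowd}
The edges of $N\bs T$ which are crowded for $\partial N$ form a narrow
subset of $H\bs D$ with finite boundary.
\end{prop}
\begin{proof}
Say that a transition $(e,e')$ is {\em leaving} for $K$ if $e$ is crowded
for $K$ but $e'$ is not crowded for $tK$, and {\em entering} if $e'$ is
crowded for $tK$ but $e$ is not crowded for $K$.

We first show that $\cU_n$ has a bounded number of leaving transitions. Let
$\sigma$ be a legal segment showing that $e$ is crowded for $K$. Extend it
in $T(K)$ to a segment $[u_1,u_2]$ of length at most $2M+2L+1$ whose ends
are branch vertices. There are branch vertices $u_1',u_2'$ of $tK$ within
$C$ of $fu_1,fu_2$, and the length of $[u_1',u_2']$ is at most some constant
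$L'$. This segment contains all of the legal segment $f(\sigma)$ apart from
at most $2C$ at either end, while $f(\sigma)$ extends at least $2M$ beyond
$f(e)$ in both directions. Hence $e'$ is the middle edge of a legal segment
of length $2M+1$ in $[u_1',u_2']$. If $e'$ is not crowded for $tK$ then it
must be within $M$ of an arc of $tK$ with length between $L$ and $L'$. Our
claim now follows from Corollary \ref{arcs} (i).

The Perron - Frobenius theorem provides $\lambda>0$ and positive
$F$-invariant functions $p,q$ on the edges of $T$ such that
\[\sum_{e'\subseteq f(e)}q(e')=\lambda q(e)\quad\mbox{for each }e,\qquad
\sum_{f(e)\supseteq e'}p(e)=\lambda p(e')\quad\mbox{for each }e'.\]
Give the transition $(e,e')$ the weight $p(e)q(e')/\lambda$ and the edge $e$
the weight $p(e)q(e)$. The weight of an edge is then equal both to the total
weight of the transitions starting there and to that of the transitions
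ending there. So the weight of the crowded edges of $\alpha\cU_n$ minus that
of the crowded edges of $\cU_n$ equals the weight of the entering
transitions of $\cU_n$ minus that of the leaving ones. The first difference
is bounded by Proposition \ref{approx}. Therefore the number of entering
transitions is bounded as well.

For an edge $e$ of $N\bs T$, let $c_n(e)$ and $c_n'(e)$ be the numbers of
crowded edges of $\cU_n$ and of $\alpha\cU_n$ lying over $e$. As $a$ runs
through coset representatives for $U$ in $N$, so does $\alpha(a)$ for
$\alpha(U)$. It follows that the sum of $|c_n(e)-c_n'(e')|$ over all edges
$(e,e')$ of $H\bs D$ is at most the number of entering and leaving
transitions of $\cU_n$. Also $\|c_n-c_n'\|$ is bounded by Proposition
\ref{approx}. Consequently
\[\sum_{(e,e')}|c_n(e)-c_n(e')|\]
is bounded. As $c_n$ is integer valued, its support is a finite set with a
bounded number of boundary edges. This support consists of edges which are
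crowded for $\partial N$, and any such edge lies in the support for all
large $n$ because $\partial U_n\rightarrow\partial N$. Both conclusions
follow.
\end{proof}

Pull this set back to $H\bs G$ under an orbit map, do the same for $T'$, and
let $\Omega\subseteq H\bs G$ be the union of the two sets. Thus $\Omega$ is
narrow and has finite boundary. It remains to understand what happens
outside $\Omega$. Let $\cL\subseteq\cK$ be the set of limits of sequences
$g_n^{-1}\partial N$, where the $Hg_n$ are distinct cosets not in $\Omega$.
The finiteness of the boundaries implies that the distance from $Hg_n$ to
$\Omega$, and to the crowded edges, tends to infinity. Hence $\cL$ is
$G$-invariant and its members have no crowded edges in either tree. By
Corollary \ref{arcs} (i) all of their finite arcs have length less than $L$.

\begin{lem} \label{small}
There is $d_0$ such that for $K\in\cL$, any two branch vertices of $T(K)$
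are at most $d_0$ apart.
\end{lem}
\begin{proof}
Let $u,v$ be branch vertices, so that they are the medians of two triples in
$K$, and let $J\geq 1$. The geodesic $[f^Ju,f^Jv]$ is covered by $d(u,v)$
legal segments, namely the images of the edges of $[u,v]$. Apart from pieces
at its ends of total length at most some $C_J$, it lies between two branch
vertices of $t^JK$ and so within arcs of length less than $L$. As $t^JK$ has
no crowded edges, we obtain
\[d(f^Ju,f^Jv)\leq 2Md(u,v)+C_J.\]
Take $a,b\in F$ which move a base point of $T$ close to $u,v$, and put
$w=a^{-1}b$. Then $|\alpha^J(w)|\leq A|w|+B_J$, where $A$ does not depend on
$J$. The medians in $T'$ of the same triples are close to the translates by
$a,b$ of a base point of $T'$, so the same argument gives a bound of this
form for $|\alpha^{-J}(w)|$. But one of these two lengths is at least
$2^J|w|$. On fixing $J$ with $2^J>A$ we get a bound on $|w|$.
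\end{proof}

\begin{lem} \label{point}
If $K\in\cL$ then $\iota(K)$ is a single point.
\end{lem}
\begin{proof}
Call a finite sequence in $G$ {\em vertical} if the exponent sum of $t$
always increases by 1, or always decreases by 1, from one term to the next.
Suppose that $x_n,y_n\in F$ tend to $\xi,\eta\in\partial F$, and that they
are the last terms of two vertical sequences with uniformly bounded steps
whose first terms are a uniformly bounded distance apart. We claim that
$\iota(\xi)=\iota(\eta)$. The sequences are uniform quasigeodesics. They
eventually avoid any given ball about the identity, because a term in that
ball would be boundedly many steps from $x_n$ or $y_n$. By hyperbolicity the
geodesics from $x_n$ to $y_n$ eventually avoid any given ball too, which
proves the claim.

Now write $K=\lim g_n^{-1}\partial N$ as in the definition of $\cL$, with
$g_n\in F$. Take distinct points $\xi,\eta\in K$ and a vertex $o$ of
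$T(\partial N)$.

First suppose that $K=\{\xi,\eta\}$ and let $e$ be an edge of the line
$T(K)$. The tree $T(\partial N)$ is the union of the $N$-translates of the
segments $[o,\alpha^i(w)o]$ for $w\in W$ and $i\in\Z$. So for large $n$ the
edge $e$ lies in a segment $[x_no,y_no]$ of $T(g_n^{-1}\partial N)$, where
$x_n\in g_n^{-1}N$ and $y_n=x_n\alpha^{i_n}(w_n)$ with $w_n\in W$. The
cosets $Ng_n$ are distinct, so $x_n$ and $y_n$ leave every finite set. Along
a subsequence they must therefore tend to the two ends of $T(K)$. As
$y_nt^{i_n}=x_nt^{i_n}w_n$, the claim applies to the sequences $(x_nt^i)$
and $(y_nt^i)$ with $i$ running from $i_n$ to 0.

Otherwise $K$ has a branch vertex, so by Lemma \ref{small} it has a prong.
We assume that this is a forward prong, the other case being symmetric. By
Corollary \ref{arcs} (ii), after passing to a subsequence and multiplying
each $g_n$ on the left by an element of $N$, there is a single forward prong
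of $\partial N$ with the following property. If $v_j$ is the foot of its
$j$th successor then $g_n^{-1}v_{j_n}$ is constant for some sequence
$j_n\rightarrow\infty$. Choose $h_j\in F$ with $d(h_jo,v_j)$ bounded and
$h_{j_n}=g_n$. The sequence of cosets $Hh_j$ has bounded steps by Lemma
\ref{prong}, and it leaves every finite set because the lengths of the
successors tend to infinity. It is outside $\Omega$ infinitely often and
$\Omega$ has finite boundary, so it is eventually outside $\Omega$. Thus
every accumulation point of $h_j^{-1}\partial N$ lies in $\cL$. By Lemma
\ref{small} there are $R_j\rightarrow\infty$ such that any branch vertex of
$\partial N$ at distance more than $d_0$ from $v_j$ is at distance at least
$R_j$.

Say that two points of $\partial N$ are $j$-equivalent if the rays to them
from $v_j$ agree for a length more than $d_0$, and hence at least $R_j$.
There are finitely many classes, each open in $\partial N$ and so infinite.
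Since $f$ is a quasi-isometry taking $v_j$ close to $v_{j+1}$, there is $k$
such that $t$ sends the $j$-classes to the $(j+1)$-classes for all
$j\geq k$.

Choose $\xi_n\in\partial N$ with $g_n^{-1}\xi_n\rightarrow\xi$. Along a
subsequence, the points $t^{k-j_n}\xi_n$ all lie in one $k$-class. Fix three
distinct points of this class, let $m_j$ be the median of their images under
$t^{j-k}$, and choose $b_j\in F$ with $d(b_jo,m_j)$ bounded. The segment
from $v_{j_n}$ to $m_{j_n}$ follows the ray to $\xi_n$ for a length at least
$R_{j_n}$, so $g_n^{-1}b_{j_n}\rightarrow\xi$. Moreover
$\alpha(b_j)^{-1}b_{j+1}$ has bounded length, so
\[g_n^{-1}t^{j_n-j}b_j\qquad(k\leq j\leq j_n)\]
is a vertical sequence with bounded steps that ends at $g_n^{-1}b_{j_n}$.
Doing the same for $\eta$ gives elements $b_j'$. The first terms of the two
sequences differ by the fixed element $b_k^{-1}b_k'$, so the claim applies
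again.
\end{proof}

We can now drop our standing assumptions and give the main result of this
section.

\begin{thm} \label{narrow}
If $G$ is virtually irreducible and $H$ is a finitely generated subgroup
then the convex core of $H\bs G$ is narrow.
\end{thm}
\begin{proof}
We are free to replace $G$ by a finite index subgroup and $H$ by its
intersection with this subgroup, so we can take $G=F\rtimes_\alpha\Z$. If
$H\leq F$ then by \cite{mss} either $H$ is quasiconvex or it has finite
index in $F$, in which case $H\bs G$ is quasi-isometric to $\Z$. If
$H\not\leq F$ then conjugation by an element of $H\setminus F$ is also a
fully irreducible atoroidal automorphism of $F$, so we can take for $t$ a
suitable power of this element. If $N$ is trivial then $H$ is cyclic and so
quasiconvex, and $N$ cannot be infinite cyclic as $\alpha$ is atoroidal.
This leaves the situation considered above.

As $N$ is an infinite normal subgroup of $H$, we have
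$\Lambda H=\Lambda N=\iota(\partial N)$. Fix a metric on $\partial G$. If
$Hg$ is in the convex core then a geodesic with both ends in
$g^{-1}\Lambda H=\iota(g^{-1}\partial N)$ passes uniformly close to the
identity, so this set has diameter at least some fixed $\epsilon>0$. If the
convex core had infinitely many vertices outside $\Omega$ then, by
compactness of $\cK$ and continuity of $\iota$, there would be $K\in\cL$
such that $\iota(K)$ has diameter at least $\epsilon$. This contradicts
Lemma \ref{point}, so the convex core lies in the union of the narrow set
$\Omega$ and a finite set.
\end{proof}

\section{Subgroup tameness}
From now on $G$ is virtually irreducible. We fix a finite presentation with
all relators of length 3 and let $X$ be its presentation complex. The cover
$X_H$ corresponding to a subgroup $H$ has 1-skeleton $H\bs G$. Given a set
of vertices in a cover of $X$, every triangle has either zero or two sides
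in its boundary. On joining the midpoints of these sides we get an embedded
graph with a product neighbourhood, whose components are two sided
{\em tracks} in the sense of \cite{dun}.

Suppose that cutting a finite connected cover of $X$ along a non separating
two sided track gives a space $B$, with copies $\Theta^-$ and $\Theta^+$ of
the track, such that $\pi_1\Theta^-$ and $\pi_1B$ have the same image $S$ in
$G$. Then $S$ is a semi-fibre, with the stable letter as $g$. We call $B$ a
{\em block}, and we form a {\em cylinder} from copies $B_1,B_2,\ldots$ of
$B$ by gluing $\Theta^+$ in each to $\Theta^-$ in the next. A
{\em cylindrical end} of $X_H$ is a copy of a cylinder, compatible with the
maps to $X$, which meets the rest of $X_H$ along its initial track. If $X_H$
has a cylindrical end then $H$ contains a conjugate of $S$.

\begin{thm} \label{main}
Let $G$ be virtually irreducible and let $H$ be a finitely generated
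subgroup. Then the convex core of $H\bs G$ is at finite Hausdorff distance
from the union of the base vertex and finitely many (possibly no) disjoint
cylindrical ends of $X_H$.
\end{thm}
\begin{proof}
By Theorem \ref{narrow} there are finite sets $A_n$ of vertices, each with
at most $C$ boundary edges, such that every vertex of the convex core lies
in $A_n$ for all large $n$. Along a subsequence they converge pointwise to a
set $A$, which contains the convex core and has finite boundary. Let $X_0$
be the full subcomplex on a ball about the base vertex, large enough that it
contains the boundary of $A$ and $\pi_1X_0$ surjects $H$. Each component of
$X_H\setminus X_0$ has all or none of its vertices in $A$. There are at most
$C$ unbounded components of the first kind, because for large $n$ each one
contains a boundary edge of $A_n$. We choose the ball to maximise their
number, so that each has exactly one end. Together they contain all but
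finitely many vertices of the convex core. Let $V$ be one of them.

Any finite two sided track $\Theta$ disjoint from $X_0$ separates $X_H$,
since otherwise it would define a non zero homomorphism from $H$ to $\Z$
that vanishes on $\pi_1X_0$. Let $E(\Theta)$ be the side not containing
$X_0$. Then $H$ is the free product of the images of the fundamental groups
of the two sides, amalgamated over the image of $\pi_1\Theta$. One factor is
all of $H$, so $\pi_1E(\Theta)$ and $\pi_1\Theta$ have the same image.

Fix a proper ray in the 1-skeleton of $V$. For large $n$ it starts in $A_n$
and eventually stays outside, so it crosses some track $\Theta_n$ of $A_n$
an odd number of times. These tracks have bounded size and they leave every
compact set, because $A_n\rightarrow A$. Thus for large $n$ the set
$E(\Theta_n)$ is an unbounded subset of $V$, and its complement in $V$ is
bounded as $V$ has one end. Now there are only finitely many possibilities
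for a track of bounded size together with its map to $X$ and a choice of
side. So we can find $\Theta=\Theta_m$ and $\Theta'=\Theta_n$ which are
isomorphic in this sense and have $\Theta'\subseteq E(\Theta)$. Let $B$ be
the compact region between them. Gluing $\Theta$ to $\Theta'$ turns $B$ into
a finite cover of $X$. As $\pi_1\Theta$, $\pi_1B$ and $\pi_1E(\Theta)$ all
have the same image $S$ in $G$, we see that $B$ is a block.

The fundamental group of the resulting cylinder also has image $S$. Hence
the cylinder and $E(\Theta)$ both lift homeomorphically to $X_S$. Each lift
is the component of the complement of the lift of $\Theta$ that lies on the
chosen side, so they coincide and $E(\Theta)$ is a cylindrical end.

It remains to see that this end stays close to the convex core. As $G$ is
not virtually cyclic there is a non trivial $s\in S$, and every block
contains a vertex $Hx$ with $xsx^{-1}\in H$ (for a suitable choice of $s$ in
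its conjugacy class). The fixed points of $xsx^{-1}$ lie in $\Lambda H$, and
the distance from $x$ to a geodesic joining them depends only on $s$.
\end{proof}

\begin{co} \label{alt}
A finitely generated subgroup $H$ of infinite index in a virtually
irreducible group is quasiconvex if and only if it contains no semi-fibre.
\end{co}
\begin{proof}
If $H$ is not quasiconvex then $X_H$ has a cylindrical end, so $H$ contains
a semi-fibre. Conversely suppose that $H$ is quasiconvex and contains a
semi-fibre $S$, with $gSg^{-1}\leq S$ as in the definition. The infinite
group $S$ lies in $g^{-n}Hg^n$ for all $n\geq 0$. Quasiconvex subgroups have
finite height \cite{gmrs}, so $g^k\in H$ for some $k>0$. But
$\langle S,g^k\rangle$ has finite index.
\end{proof}

These results cover every group in the subgroup tameness conjecture.

\begin{prop} \label{endo}
Let $\beta$ be a fully irreducible injective endomorphism of $F$ whose
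mapping torus $G=\langle F,t\,|\,twt^{-1}=\beta(w)\rangle$ is word
hyperbolic. Then $G$ is virtually irreducible.
\end{prop}
\begin{proof}
By \cite{hw2} and \cite{agol} the group $G$ is virtually special, and its
first $L^2$-Betti number is zero by \cite{luck}. So by \cite{kie} some
finite index subgroup surjects $\Z$ with finitely generated kernel. This
kernel is finitely presented by \cite{fh} and hence, as $G$ has
cohomological dimension 2, it is free by \cite{bie}. The monodromy is
atoroidal since $G$ is hyperbolic. If it were not fully irreducible then $G$
would have a subgroup of infinite index which is the mapping torus of a non
trivial finite rank free group, and this is ruled out by \cite{mut}.
\end{proof}

\section{Other properties of finitely generated subgroups}
In this section $H$ is a finitely generated subgroup of a virtually
irreducible group $G$. Let $Y$ be the full subcomplex of $X_H$ on a large
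neighbourhood of the convex core. By Theorem \ref{main} we can take $Y$ to
be the union of a compact connected space $Y_0$ and finitely many
cylindrical ends. The preimage of $Y$ in the Cayley graph is a large
neighbourhood of a quasiconvex set, so it is connected and
quasi-isometrically embedded.

\begin{prop} \label{dist}
The distortion of $H$ in $G$ is at most exponential.
\end{prop}
\begin{proof}
A block $B$ is compact and $\pi_1\Theta^-$ has the same image in $G$ as
$\pi_1B$. So there is $C$ such that any path in $B$ with ends in $\Theta^-$
is homotopic in $X_H$ to a path in $\Theta^-$ at most $C$ times as long. An
element of $H$ with length $n$ in $G$ is represented by a loop of length $n$
in $Y$, which reaches no further than the $n$th block of any end. By pushing
it back one block at a time we obtain a loop in $Y_0$ of length at most
$nC^n$.
\end{proof}

This already decides membership in any fixed $H$. To obtain a single
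algorithm we use the local to global principle for quasigeodesics, in the
spirit of the detection of quasiconvexity in \cite{kdq}.

\begin{thm} \label{memb}
If $G$ is virtually irreducible then there is an algorithm which, given
$h_1,\ldots ,h_r,g\in G$, decides whether $g$ lies in
$H=\langle h_1,\ldots ,h_r\rangle$.
\end{thm}
\begin{proof}
For each $k$ we can compute $R$ and $k'$ such that every $R$-local
$(k,k)$-quasigeodesic in the Cayley graph is a $(k',k')$-quasigeodesic
(\cite{cdp} Chapter 3). Consider a based graph $\Gamma$, with edges labelled
by generators of $G$, which consists of a finite graph and finitely many
periodic half infinite chains of finite graphs. Let $H_\Gamma\leq G$ be the
group of values of the loops at the base vertex. We call $(\Gamma,k)$ a
{\em model} if for every path in $\Gamma$ of length at most $R$, with value
$x\in G$ say, there is a path with the same ends and the same value whose
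length is at most $k|x|+k$. By periodicity this is a finite check, so the
models can be enumerated.

In a model, a shortest based loop with a given value $x$ is an $R$-local
$(k,k)$-quasigeodesic, so its length is bounded by a computable function of
$k$ and $|x|$. Hence we can decide whether $x\in H_\Gamma$. Moreover the
1-skeleton of $Y$ is a model for some $k$, and its group is $H$. We now run
two searches in parallel, one for an expression of $g$ as a word in the
$h_i$ and the other for a model whose group contains every $h_i$ but not
$g$. Exactly one of them terminates.
\end{proof}

The usual route to such an algorithm is subgroup separability, and we can
say exactly how far that route goes. Call $H$ a {\em virtual fibre} if some
finite index subgroup of $H$ is the kernel of a surjection to $\Z$ from a
finite index subgroup of $G$.

\begin{prop} \label{sep}
The subgroup $H$ is separable in $G$ if and only if it is quasiconvex or a
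virtual fibre.
\end{prop}
\begin{proof}
Virtual fibres are clearly separable, and quasiconvex subgroups are
separable by \cite{hw1}, \cite{agol} and \cite{hagw}. Suppose that $H$ is
separable but not quasiconvex, so that it has infinite index and contains a
semi-fibre $S$. Let $g$ and $\psi:\langle S,g\rangle\rightarrow\Z$ be as in
the definition. In any finite quotient of $G$ the images of $S$ and
$g^{-n}Sg^n$ are nested and conjugate, so they are equal. Hence $H$ contains
the union of the groups $g^{-n}Sg^n$, which is ${\rm ker}\,\psi$. As $H$ has
infinite index we must have $H\cap\langle S,g\rangle={\rm ker}\,\psi$.
\end{proof}

Our last property can fail for hyperbolic subgroups of general hyperbolic
groups, by \cite{bar}.

\begin{prop} \label{ct}
The group $H$ is word hyperbolic and its inclusion in $G$ extends
continuously to a map $\partial H\rightarrow\partial G$.
\end{prop}
\begin{proof}
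We can assume that $H$ has infinite index, in which case it is hyperbolic
and locally quasiconvex by \cite{lin} Corollary 1.2 and \cite{mut}. Let
$\tilde Y$ be the preimage of $Y$ in the universal cover of $X$. This is a
hyperbolic space whose boundary embeds in $\partial G$. The lifts of the
tracks bounding the blocks decompose $\tilde Y$ as a tree of spaces, with
finitely many isometry types of pieces, and one vertex space is acted on
cocompactly by $H$. Every vertex and edge space is acted on cocompactly by a
finitely generated subgroup of $H$. So these spaces are hyperbolic and the
edge spaces are quasi-isometrically embedded in the vertex spaces. By the
main theorem of \cite{mtr}, the inclusion of a vertex space in such a
hyperbolic tree of spaces extends continuously to the boundaries.
\end{proof}

\section{Examples}
We finish by looking at some known groups, to see what our results say about
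them and why the statements take the form they do.

\medskip\noindent
{\bf Example 6.1}: The Sapir group\\
Let $G=\langle a,b,t\,|\,tat^{-1}=ab,\ tbt^{-1}=ba\rangle$. The endomorphism
$\beta$ of $S=\langle a,b\rangle$ given by conjugation by $t$ is injective
but not surjective. It is also fully irreducible. Indeed if $w$ is primitive
and $\beta^k(w)$ is conjugate to a power of $w$, then abelianising shows
that $w$ is conjugate to $(ab)^{\pm1}$, whereas $\beta^k(ab)$ is a positive
word containing $bb$. Thus $G$ is word hyperbolic by \cite{mut2} and
virtually irreducible by Proposition \ref{endo}. In particular its
membership problem is decidable even though the semi-fibre $S$ is not
separable.

We now show that ``contains'' cannot be replaced by ``is'' in Corollary
\ref{alt}. The argument works for every non surjective $\beta$ in
Proposition \ref{endo}. Put $S_i=t^{-i}St^i$, choose
$x_1\in S_1\setminus S_0$ and let
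$x_i=t^{1-i}x_1t^{i-1}\in S_i\setminus S_{i-1}$. The $2^k$ elements
$x_1^{\epsilon_1}\cdots x_k^{\epsilon_k}$ with $\epsilon_i\in\{0,1\}$ have
length at most linear in $k$ and lie in different right cosets of $S$. So
$S\bs G$ has exponential growth, whereas by Theorem \ref{main} any bounded
neighbourhood of its convex core has linear growth. Hence
$\Lambda S\neq\partial G$.

As $S$ acts freely and properly discontinuously on
$\partial G\setminus\Lambda S$, there is a non empty open set which is
disjoint from all of its translates by non trivial elements of $S$. Some
conjugate of $t$ has both fixed points in this set, and if $h$ is a high
power of this conjugate then $H=\langle S,h\rangle$ is the free product
$S*\langle h\rangle$ by ping-pong. This has infinite index since $G$ has one
end, so it is not quasiconvex by Corollary \ref{alt}. Now suppose that
$\psi$ is a homomorphism to $\Z$ from a finite index subgroup containing
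$H$, with $\psi(H)=0$. Its kernel is normalised by a power of $t$, so it
contains every $S_i$ as well as $h$. These generate a finite index subgroup,
which forces $\psi=0$. Thus $H$ is neither quasiconvex nor a semi-fibre.

\medskip\noindent
{\bf Example 6.2}: Geometric and random automorphisms\\
A fully irreducible automorphism which is not atoroidal is induced by a
pseudo-Anosov homeomorphism of a surface with boundary \cite{bh}. Its
mapping torus is then the fundamental group of a cusped hyperbolic
3-manifold, which is subgroup separable by \cite{wis} and the tameness
theorem. Along with Theorem \ref{memb}, this shows that the membership
problem is decidable in $F\rtimes_\alpha\Z$ for every fully irreducible
automorphism $\alpha$. In rank at least 3, a long random product of
generators of ${\rm Aut}(F)$ is both fully irreducible and atoroidal with
probability tending to 1 \cite{riv}. In this sense all of our results hold
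for a generic free by cyclic group.

\medskip\noindent
{\bf Example 6.3}: The hyperbolic hydra groups\\
In \cite{bdr} there are word hyperbolic free by cyclic groups with finitely
generated free subgroups whose distortion exceeds every finite tower of
exponentials. Their monodromies are reducible, so Proposition \ref{dist},
and hence Theorem \ref{main}, fails without irreducibility. The
approximation in Section 2 and the count of long arcs in Corollary
\ref{arcs} remain valid for these groups. What is lost is the connected
graph $D$, which allowed us to turn near invariance under the monodromy into
a bound on the whole boundary.

\end{document}
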